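# Optimal flow-augmentation in undirected graphs, and a $k^{O(k)}$ bound in directed graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flow-augmentation adds random edges to a graph so that an unknown minimal $st$-cut of size at most $k$ becomes a minimum cut. The best known success probabilities are $2^{-O(k\log k)}$ in undirected graphs and $2^{-O(k^4\log k)}$ in directed graphs. We settle the undirected case: the optimal probability is $2^{-\Theta(k)}$. In directed graphs we achieve $2^{-O(k\log k)}$. Both algorithms can be derandomized. In particular, Weighted $st$-Cut can be solved deterministically in time $2^{O(k)}\cdot\mathrm{poly}$ in undirected graphs and $2^{O(k\log k)}\cdot\mathrm{poly}$ in directed graphs.

## 1. Introduction

Graphs have $n$ vertices and $m$ edges of capacity 1. Parallel edges are allowed and loops are ignored. For a set $A$ of vertex pairs, $G+A$ is $G$ with these pairs added as edges (arcs, if $G$ is directed) of infinite capacity. An *$st$-cut* is a set of capacity-1 edges meeting every $s$–$t$ path. We say that $A$ *augments* $Z$ if $Z$ is a minimum $st$-cut of $G+A$.

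Flow-augmentation is the task of sampling $A$, without knowing $Z$, so that every inclusion-minimal $st$-cut $Z$ of size at most $k$ is augmented with probability bounded below in terms of $k$ alone. It was introduced by Kim, Kratsch, Pilipczuk and Wahlström. It underlies the FPT algorithms for Weighted $st$-Cut, Weighted Directed Feedback Vertex Set and Chain SAT [7], and the Boolean MinCSP dichotomy [9].

### Previous results

- For undirected graphs, the best known probability is $2^{-O(k\log k)}$ [8]. No matching deterministic version is given there.
- For directed graphs, it is $2^{-O(k^4\log k)}$. The deterministic version lists $2^{O(k^4\log k)}(\log n)^{O(k^3)}$ sets [7].

Recent work inherits the directed bound. Anand, Saranurak and Wang [2] record $O(k^4\log k)$ as the current exponent and note that any improvement would improve their results. The same exponent appears in the exact-weight cut algorithms of Kundu et al. [10].

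### New results

**Theorem 1 (undirected graphs).**

(a) There is a randomized polynomial-time algorithm that, given an undirected graph $G$ and vertices $s,t$, outputs a set $A$ that augments each minimal $st$-cut $Z$ with probability at least $2^{-15|Z|}$.

(b) Given also $k$, one can deterministically list $2^{O(k)}m^{o(1)}$ sets, in time $2^{O(k)}(n+m)^{O(1)}$, such that every minimal $st$-cut of size at most $k$ is augmented by one of them.

(c) For every positive $k$ divisible by 3 there is a graph in which, for every distribution of $A$, some minimal $st$-cut of size $k$ is augmented with probability at most $(k+1)2^{-2k/3}$. The same holds for directed graphs.

Applications in directed graphs use a stronger form of augmentation, defined in [7]. Let $Z$ be an $st$-cut of a digraph $G$, and let $S$ be the set of vertices reachable from $s$ in $G-Z$. Then $Z$ is a *star cut* if it equals the set $\delta^+(S)$ of arcs leaving $S$. Its *core* in $G+A$ consists of the arcs of $Z$ whose heads reach $t$ in $(G+A)-Z$.

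Let $\mathcal P$ be a maximum flow of $G+A$, given as a family of paths. The pair $(A,\mathcal P)$ is *compatible* with the star cut $Z$ if:

- no arc of $A$ leaves $S$;
- each path of $\mathcal P$ contains exactly one arc of $Z$, and these arcs form the core of $Z$ in $G+A$.

The core is then a minimum cut. A minimal cut is a star cut equal to its own core, so a compatible pair augments it.

**Theorem 2 (directed graphs).** There is a randomized polynomial-time algorithm that, given a digraph $G$, vertices $s,t$ and an integer $1\le k\le m$, outputs a set $A$ and a maximum flow $\mathcal P$ of $G+A$. For each star cut $Z$ of size at most $k$, the pair is compatible with $Z$ with probability at least $(5k)^{-12k}$.

One can also deterministically list $2^{O(k\log k)}n^{o(1)}$ pairs, in time $2^{O(k\log k)}(n+m)^{O(1)}$, such that every such $Z$ is compatible with one of them.

Theorem 1 determines the undirected dependence on $k$ up to the constant in the exponent. We do not show that Theorem 2 is tight. We also do not optimize the polynomial factors, whereas the sampler of [8] is linear in the size of the graph.

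### Ideas and credit

A recent application of flow-augmentation is the algorithm of Dehaleesan, Drange, Fomin, Golovach and Morelle [3] for diverse minimum cuts. It uses two ideas. First, by color coding [1], each edge of the unknown cut guesses a little data about itself, and edges with the wrong data are made uncuttable. Second, cuts are treated as prefixes of linear orders derived from a maximum flow, a view related to that of Picard and Queyranne [12]. In [3], flow-augmentation is a black box and dominates the running time. These two ideas have loose analogues in our algorithms for flow-augmentation itself.

In undirected graphs, the data guessed by an edge is its value in a random integer flow. We generate this flow one binary digit at a time, using cycle-space sampling [13] and the covering lemma behind Jaeger's 8-flow theorem [6].

In directed graphs, we maintain $O(k)$ vertex orders that have a prefix or suffix on a known side of the cut. These orders stay valid when the flow changes, so $O(k)$ rounds suffice. The use of the last residually reachable vertex of a flow path comes from [7].

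## 2. Random circulations with prescribed values

Let $H$ be an undirected graph with a fixed reference orientation. A *circulation* is a map $\varphi:E(H)\to\mathbb Z$ satisfying flow conservation at every vertex. Negative values are allowed. Its net value across every edge boundary $\delta(U)$ is zero. An *even subgraph* is an edge set in which every vertex has even degree.

**Theorem 3.** In polynomial time one can sample a circulation $\varphi$ of $H$ with the following property. For every $Z\subseteq E(H)$ and every circulation $\varphi^*$ with $|\varphi^*|\le1$ on $Z$,
$$\Pr[\varphi=\varphi^*\text{ on }Z]\ge 2^{-15|Z|}.$$

### 2.1 Free sets

Call $X\subseteq E(H)$ *free* if $H-X$ has the same components as $H$. Equivalently, $X$ contains no nonempty set $\delta(U)$. The free sets are the independent sets of the cographic matroid of $H$. Its rank function is
$$\rho(X)=|X|-\bigl(c(H-X)-c(H)\bigr),$$
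where $c$ counts components.

Two non-bridge edges $e,f$ are *in series* if $e=f$ or $\{e,f\}$ is not free. This is parallelism in the cographic matroid, so it is an equivalence relation. We use three standard facts.

**(F1)** A free set contains no bridge and at most one edge of each series class. Replacing its edges by edges in series with them gives a free set.

**(F2)** If $e$ and $f$ are in series, then $\varphi(e)=\pm\varphi(f)$ for every circulation $\varphi$, and every even subgraph contains both or neither.

**(F3)** If $X$ is free, the $\mathbb F_2$-linear map $C\mapsto C\cap X$ from even subgraphs to subsets of $X$ is onto. Indeed, each $e\in X$ lies on a cycle meeting $X$ only in $e$.

Choose one representative from each series class, and let $E^*$ be the set of representatives. Write $e^*$ for the representative of $e$, and $X^*=\{e^*:e\in X\}$ for a free set $X$.

**Lemma 4 (after Jaeger [6]).** The set $E^*$ can be partitioned in polynomial time into three free sets $B_1,B_2,B_3$, possibly empty.

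*Proof.* By Edmonds' matroid partition theorem [4], such a partition exists and can be found in polynomial time if $|X|\le3\rho(X)$ for all $X\subseteq E^*$.

Consider a component of $H-X$ that is not a component of $H$. Its edge boundary is a nonempty subset of $X$. This boundary has at least three edges, because all subsets of $E^*$ of size at most two are free. Each edge lies in at most two such boundaries, so there are at most $2|X|/3$ such components. Hence $\rho(X)\ge|X|/3$. ∎

The next lemma lets us freeze the values on part of $Z$ while keeping the rest of $Z$ free.

**Lemma 5.** Let $Z$ and $B\subseteq E^*$ be free, and let $F\subseteq Z$ satisfy $F^*\subseteq B$. There is a set $K$ with $F^*\subseteq K\subseteq B$ and $|K|\le|Z|$ such that, for every $I\subseteq B$ with $I\cap K=F^*$:

(i) $Z\setminus F$ is disjoint from $I$ and is free in $H-I$;

(ii) every circulation that vanishes on $I$ vanishes on $F$, and every even subgraph that avoids $I$ avoids $F$.

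*Proof.* By (F1), $Z^*$ is free and $|Z^*|=|Z|$. Extend $Z^*$ to a maximal free subset $J$ of $Z^*\cup B$. Since $B$ is free, $|J|\ge|B|$. Put $K=B\setminus(J\setminus Z^*)$. Then $F^*\subseteq K$, and
$$|K|=|B|-|J|+|Z|\le|Z|.$$

If $I\cap K=F^*$, then $I\subseteq F^*\cup(J\setminus Z^*)$. So $I$ and $(Z\setminus F)^*$ are disjoint subsets of the free set $J$. By (F1), $I$ and $Z\setminus F$ are disjoint and their union is free. This proves (i). Part (ii) follows from $F^*\subseteq I$ and (F2). ∎

### 2.2 The sampler

The procedure $\mathrm{Sample}(H,r)$ returns the zero circulation if $r=0$. Otherwise it does the following.

1. Choose a uniformly random even subgraph $C$. Decompose it into cycles and orient each cycle. This gives a circulation $\psi_0$ with support $C$ and values in $\{-1,0,1\}$.
2. Set $\psi=\psi_0$ or $\psi=-\psi_0$, each with probability $1/2$.
3. Choose $B$ uniformly from the three sets of Lemma 4.
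4. Choose a uniformly random subset $I\subseteq B$.
5. Compute $\varphi'=\mathrm{Sample}(H-I,r-1)$, extend it by zero on $I$, and return $\psi+2\varphi'$.

Series classes are recomputed in each call. The output is a circulation with absolute values below $2^r$. Thus $\mathrm{Sample}(H,|E(H)|)$ runs in polynomial time.

**Lemma 6.** Let $Z$ be free, with $z=|Z|\le r$, and let $a:Z\to\{-1,0,1\}$. Then $\mathrm{Sample}(H,r)$ agrees with $a$ on $Z$ with probability at least $2^{-15z}$.

*Proof.* We use induction on $z$. The case $z=0$ is trivial. For $z\ge1$, consider the following events, each conditioned on the preceding ones.

1. By (F3), with probability $2^{-z}$ we have $C\cap Z=\{e\in Z:a(e)\ne0\}$.
2. On each edge of $Z$, at least one of $\psi_0$ and $-\psi_0$ now agrees with $a$. So with probability at least $1/2$, $\psi$ agrees with $a$ on at least $z/2$ edges.
3. Let $F=\{e\in Z:\psi(e)=a(e),\ e^*\in B\}$ and $f=|F|$. With probability at least $1/3$ we have $f\ge z/6$, and in particular $f\ge1$.
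4. With probability at least $2^{-z}$ we have $I\cap K=F^*$, where $K$ is given by Lemma 5.

By the first event, $a'=(a-\psi)/2$ takes values in $\{-1,0,1\}$ on $Z$. It vanishes on $F$, and so does $\varphi'$ by Lemma 5(ii). By Lemma 5(i) and induction, $\varphi'=a'$ on $Z\setminus F$ with probability at least $2^{-15(z-f)}$. In that case $\psi+2\varphi'=a$ on all of $Z$.

Put $g=\lceil z/6\rceil$, so that $1\le g\le f$. The total probability is at least
$$\tfrac16\,4^{-z}\,2^{-15(z-g)}\ \ge\ 2^{-3g}\,2^{-12g}\,2^{-15(z-g)}=2^{-15z}.\qquad∎$$

*Proof of Theorem 3.* Run $\mathrm{Sample}(H,|E(H)|)$. Let $Z_0$ be a maximal free subset of $Z$. Each $e\in Z\setminus Z_0$ lies in some $\delta(U)\subseteq Z_0\cup\{e\}$. Hence two circulations that agree on $Z_0$ agree on $Z$. Apply Lemma 6 to $Z_0$. ∎

## 3. Proof of Theorem 1

### (a) The algorithm

Let $H$ be $G$ with a new edge $ts$. Sample $\varphi$ by Theorem 3. For every edge $e$ of $G$ with $|\varphi(e)|\ge2$, put the pair of its ends into $A$.

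Let $Z$ be a minimal $st$-cut. By minimality, each $e\in Z$ lies on an $s$–$t$ path that meets $Z$ only in $e$. Close each of these paths with the edge $ts$, and let $\varphi^*$ be the sum of the resulting unit circulations. Let $S$ be the component of $s$ in $G-Z$. Then $Z=\delta_G(S)$, and $\varphi^*$ sends exactly one unit out of $S$ along each edge of $Z$.

With probability at least $2^{-15|Z|}$, $\varphi$ does the same. In that event every pair in $A$ is parallel to an edge outside $Z$, so $Z$ remains a cut in $G+A$. The restriction of $\varphi$ to $G$ is an $s$–$t$ flow of value $|Z|$, and it can be routed within the capacities of $G+A$. So $Z$ is a minimum cut. ∎

*Remark.* The proof also covers the more general cuts of [8]. There $Z$ is an $st$-cut in which the subset $Z_{s,t}$ of edges joining the components of $s$ and $t$ in $G-Z$ is itself an $st$-cut. Define $\varphi^*$ using only the edges of $Z_{s,t}$. On success, $Z_{s,t}$ is a minimum cut of $G+A$, and $\varphi$ gives a maximum flow avoiding $Z\setminus Z_{s,t}$.

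### (b) Derandomization

A family of subsets of an $m$-element set is *$z$-universal* if it induces all subsets on every set of at most $z$ elements. Naor, Schulman and Srinivasan [11] construct such families of size $2^{O(z)}\log m$ in time $2^{O(z)}m^{O(1)}$. These families replace step 4 of the sampler. For step 1 we use the following lemma.

**Lemma 7.** Given $H$ and $z$, one can list $2^{O(z)}(\log m)^{O(\log(z+1))}$ even subgraphs that induce all subsets on every free set of size at most $z$. The running time is polynomial in this bound and in the size of $H$.

*Proof.* For $z=0$, list only $\emptyset$. Otherwise, branch over $B\in\{B_1,B_2,B_3\}$, over $I\subseteq B$ from a $z$-universal family, and over $I_1\subseteq I$ from a $z$-universal family. Since $I$ is free, (F3) provides an even subgraph $C_0$ with $C_0\cap I=I_1$. List $C_0\triangle C'$ for every $C'$ in the recursively computed list for $H-I$ and $\lfloor2z/3\rfloor$. The size bound follows because the parameter decreases geometrically.

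Let $Z$ be free with $|Z|\le z$, and let $Z_1\subseteq Z$ be the desired subset. In some branch:

- the set $F=\{e\in Z:e^*\in B\}$ has size at least $|Z|/3$;
- $I$ is as in Lemma 5;
- $I_1\cap F^*=(Z_1\cap F)^*$.

Then $C_0\cap F=Z_1\cap F$ by (F2), and every $C'$ avoids $F$. The set $Z\setminus F$ is free in $H-I$, so by induction some $C'$ agrees with $Z_1\triangle C_0$ on it. For this $C'$ we have $(C_0\triangle C')\cap Z=Z_1$. ∎

Now run the sampler with a size bound $z$, initially $k$. Branch over $C$ from Lemma 7, both signs, the three sets $B$, and $I$ from a $z$-universal family. Recurse with the bound $\lfloor5z/6\rfloor$, stopping at zero. In some branch, the four events of Lemma 6 hold at every level.

There are $O(\log(k+1))$ levels, and their size bounds sum to $O(k)$. The number of branches is therefore at most
$$2^{O(k)}(\log m)^{O(\log^2(k+1))}\le 2^{O(k)}\,2^{O(\log^4(k+1)+(\log\log m)^2)}=2^{O(k)}m^{o(1)}.\qquad∎$$

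### (c) Optimality

Let $k=3r$. Take $2r$ vertices besides $s$ and $t$, and join each of them to $s$ by one edge and to $t$ by two. For each set $U$ of $r$ of these vertices, $Z_U=\delta(\{s\}\cup U)$ is a minimal cut of size $3r$.

Suppose that $A$ augments both $Z_U$ and $Z_{U'}$, where $U\ne U'$. Then no pair of $A$ leaves $\{s\}\cup U$ or $\{s\}\cup U'$, so none leaves their intersection. The intersection defines a cut of size $2r+|U\cap U'|<3r$, a contradiction.

So the $\binom{2r}{r}\ge4^r/(2r+1)$ events "$A$ augments $Z_U$" are disjoint, which gives the bound. For digraphs, orient all edges away from $s$ and towards $t$. ∎

## 4. Proof of Theorem 2

Represent every infinite-capacity arc by $k+1$ parallel unit arcs. This also allows such arcs in the input.

For the analysis, fix a star cut $Z=\delta^+(S)$ with $|Z|\le k$, and let $T=V(G)\setminus S$. Call a set of added arcs *safe* if none of them goes from $S$ to $T$.

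### 4.1 The state

The algorithm maintains a set $A$, initially empty, and two collections of vertex sequences, called *source lists* and *sink lists*. Initially $(s)$ is the only source list and $(t)$ is the only sink list. Lists are never changed or removed.

In each round the algorithm computes a maximum flow of $G'=G+A$, consisting of $\lambda$ arc-disjoint simple $s$–$t$ paths. It aborts if $\lambda>k$. The residual graph $D$ is $G'$ with the arcs of these paths reversed.

If $A$ is safe, then $Z=\delta^+_{G'}(S)$. Each flow path leaves $S$ once more than it enters $S$, so
$$|\delta_D^+(S)|=|Z|-\lambda\le k.\tag{1}$$

The following objects are used only in the analysis.

- The *good part* of a source list is its longest prefix contained in $S$. Let $X$ be the union of these good parts.
- The *good part* of a sink list is its longest suffix contained in $T$. Let $Y$ be the union of these good parts.
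- $R$ is the set of vertices reachable from $X$ in $D$.
- $R'$ is the set of vertices that reach $Y$ in $D$.
- $T'$ is the set of vertices that reach $t$ in $G'-Z$. If $A$ is safe, then $T'\subseteq T$.

Good parts do not depend on $A$ or on the flow. Since $D$ contains the reversed flow paths, $R$ meets each flow path in a prefix and $R'$ meets it in a suffix.

### 4.2 Staircases

Let $L=(a_1,\dots,a_p)$ and $W=(w_1,\dots,w_q)$ be vertex sequences. Call $(i,j)$ *linked* if $a_i$ reaches $w_j$ in $D$, possibly by a path of length zero. Say that $(i',j')$ *dominates* $(i,j)$ if $i'\le i$ and $j'\ge j$.

The *staircase* of $(L,W)$ consists of the linked pairs that are dominated by no other linked pair. It can be written as $(i_1,j_1),\dots,(i_h,j_h)$, with both coordinates strictly increasing. Every linked pair is dominated by a staircase pair.

For each $\ell$, choose a path $Q_\ell$ in $D$ from $a_{i_\ell}$ to $w_{j_\ell}$. **These paths are pairwise vertex-disjoint.** Indeed, if $Q_\ell$ met $Q_{\ell'}$ with $\ell<\ell'$, then $(i_\ell,j_{\ell'})$ would be linked and would dominate $(i_\ell,j_\ell)$.

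### 4.3 The operations

An operation aborts the algorithm if its staircase is empty.

**Join$(L,W)$**, for a source list $L$ and a sink list $W$. Compute their staircase and add to $A$ the arcs
$$(s,a_{i_1}),\qquad (w_{j_\ell},a_{i_{\ell+1}})\ \text{ for }1\le \ell<h,\qquad (w_{j_h},t).$$

**Lemma 8.** Suppose that $A$ is safe and that some vertex in the good part of $L$ reaches, in $D$, some vertex in the good part of $W$. Then Join$(L,W)$ keeps $A$ safe and increases the maximum flow value.

*Proof.* By domination, some staircase pair $(i_b,j_b)$ has $i_b$ in the good prefix of $L$ and $j_b$ in the good suffix of $W$. Thus $a_{i_\ell}\in S$ for all $\ell\le b$, and $w_{j_\ell}\in T$ for all $\ell\ge b$. Every new arc therefore has its head in $S$ or its tail in $T$, so it is safe.

The new arcs and $Q_1,\dots,Q_h$ form an $s$–$t$ walk in the new residual graph. Hence the flow can be increased. ∎

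**Extend$(L,P)$**, for a source list $L$ and a flow path $P=(w_1,\dots,w_q)$. Compute the staircase of $(L,P)$ and put $j_{h+1}=q$. For $1\le\ell\le h$, the *segment* $\sigma_\ell$ is the subpath of $P$ from $w_{j_\ell}$ to $w_{j_{\ell+1}}$. Keep each segment independently with probability $1/(2k)$. The vertices of the kept segments, in their order on $P$, form a new source list.

**Lemma 9.** Suppose that $A$ is safe. Let $u$ be the last vertex of $P$ in $R$. Suppose that $u\in S$ and that $u$ is reachable in $D$ from the good part of $L$. Let $e$ be the first arc of $Z$ on the subpath of $P$ from $u$ to $t$.

Then, with probability at least $1/(6k)$, a segment containing $e$ is kept and all vertices of the new list up to and including the tail of $e$ lie in $S$.

*Proof.* Write $u=w_j$. Some linked pair $(i,j)$ has $i$ in the good prefix of $L$. Let $(i_b,j_b)$ be a staircase pair dominating it. Then $i_b$ is also in the good prefix, so $w_{j_b}\in R$. Since $j_b\ge j$, the choice of $u$ forces $j_b=j$.

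Thus $\sigma_b$ starts at $u$, and $e$ lies in a segment $\sigma_c$ with $c\ge b$. The subpath of $P$ from $u$ to the tail of $e$ lies in $S$. It includes $\sigma_b,\dots,\sigma_{c-1}$ and the part of $\sigma_c$ up to the tail of $e$.

Call a segment $\sigma_\ell$ *bad* if $\ell<b$ and it meets $T$. There are two kinds.

- The segment starts in $T$. Since $a_{i_\ell}\in S$, the path $Q_\ell$ contains an arc of $\delta_D^+(S)$. The paths $Q_\ell$ are disjoint, so by (1) there are at most $k$ such segments.
- The segment starts in $S$. Then it contains an arc of $Z\setminus\{e\}$. Segments are arc-disjoint, so there are at most $k-1$ such segments.

It suffices to keep $\sigma_c$ and discard all bad segments. This has probability at least
$$\frac1{2k}\Bigl(1-\frac1{2k}\Bigr)^{2k-1}\ge\frac1{6k}.\qquad∎$$

**Co-extend$(W,P)$** is the mirror image of Extend and creates a sink list. It is obtained by reversing all arcs and lists and exchanging $s$ with $t$. The proof of Lemma 9 does not use that $S$ is reachable from $s$. Its mirror image therefore holds, with $S,R$ replaced by $T,R'$.

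**Finish.** For each flow path $P$, choose a uniformly random source list $L$ and sample segments as in Extend$(L,P)$. Connect $s$, the kept segments in order, and $t$ by new arcs added to $A$, omitting an arc when its ends coincide. This gives an $s$–$t$ path $\widehat P$ whose vertices form a subsequence of $P$. If the paths $\widehat P$ form a maximum flow of $G+A$, output them together with $A$. Otherwise abort.

### 4.4 The algorithm and its analysis

Run at most $3k+1$ rounds. In each round, choose one of the four operations uniformly at random, choose its arguments uniformly at random, and perform it. Abort if no arguments are available, or if the last round ends without output. On aborting, return $A=\emptyset$ and a maximum flow of $G$. This takes polynomial time.

Define the potential
$$\Phi=\lambda+|\{e\in Z:\operatorname{tail}(e)\in X\}|+|\{e\in Z:\operatorname{head}(e)\in Y\}|.$$
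None of its terms ever decreases, and $\Phi\le3k$ while $A$ is safe. Consider a round that begins with $A$ safe. There are at most $4k$ lists of each kind and at most $k$ flow paths. At least one of the following cases applies.

**Case 1: $S\not\subseteq R$.** Every vertex of $S$ is reachable from $s\in R$ inside $G[S]$. So some arc $(u,v)$ of $G[S]$ has $u\in R$ and $v\notin R$. This arc is not in $D$, so it lies on a flow path $P$, and $u$ is the last vertex of $P$ in $R$.

Choose a source list $L$ whose good part reaches $u$, and apply Lemma 9. Since $(u,v)\notin Z$, the tail of the arc $e$ in that lemma is at or after $v$ on $P$. It is therefore outside $R$, and so outside $X$. With probability at least $1/(6k)$, Extend$(L,P)$ puts this tail into $X$ and increases $\Phi$.

**Case 2: $T'\not\subseteq R'$.** Every vertex of $T'$ reaches $t\in R'$ inside $G'[T']$. So some arc $(u,v)$ of $G'[T']$ has $u\notin R'$ and $v\in R'$. It lies on a flow path $P$, and $v\in T$ is the first vertex of $P$ in $R'$.

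The last arc of $Z$ before $v$ on $P$ has its head at or before $u$, hence outside $Y$. Choose a sink list $W$ whose good part is reachable from $v$ in $D$. With probability at least $1/(6k)$, Co-extend$(W,P)$ puts this head into $Y$ and increases $\Phi$.

**Case 3: $R\cap R'\ne\emptyset$.** Some pair of lists satisfies the hypothesis of Lemma 8. Joining them keeps $A$ safe and increases $\Phi$.

**Case 4: $S\subseteq R$, $T'\subseteq R'$ and $R\cap R'=\emptyset$.** Every core arc goes from $S$ to $T'$ and hence leaves $R$. It therefore lies on a flow path and is the unique arc of that path leaving $R$. Conversely, the last arc $e_P$ of $Z$ on a flow path $P$ is a core arc. So the core consists exactly of the $\lambda$ arcs $e_P$, and the tail of $e_P$ is the last vertex of $P$ in $R$.

Suppose that Finish is chosen. For each $P$, independently and with probability at least $1/(24k^2)$, it picks a list whose good part reaches the tail of $e_P$ and the event of Lemma 9 occurs with $e=e_P$. Suppose this happens for every $P$.

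Then each $\widehat P$ lies in $S$ before $e_P$ and in $T'$ after $e_P$. Every new arc therefore lies inside $S$ or inside $T'$. Such arcs are safe and do not change $T'$, so they do not change the core. The core is an $st$-cut, because it contains the last arc of $Z$ on any $s$–$t$ path. Hence the $\lambda$ paths $\widehat P$ form a maximum flow, and the output is compatible with $Z$.

**The probability.** Put $p=1/(96k^3)$. In Cases 1 and 2, the round increases $\Phi$ and keeps $A$ safe with probability at least
$$\frac14\cdot\frac1{4k}\cdot\frac1k\cdot\frac1{6k}=p.$$
In Case 3 the corresponding probability is at least $\frac14(4k)^{-2}\ge p$. After at most $3k$ such rounds, Case 4 must apply. That round succeeds with probability at least $\frac14(24k^2)^{-k}\ge p^k$. The total success probability is at least
$$p^{4k}\ge(5k)^{-12k}.$$

### 4.5 Derandomization

Branch over all choices of operations, lists and paths. When sampling segments, we need to keep one index $c\le n$ and discard at most $2k-1$ other indices. The differences between $c$ and these indices have at most $(2k-1)\log_2n$ prime factors in total. So one of the first $\lceil2k\log_2n\rceil$ primes divides none of them.

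Branch over these primes and over all residue classes modulo the chosen prime, and keep the segments whose indices lie in the chosen class. A run makes $O(k)$ choices, each with $(2k\log_2 n)^{O(1)}$ options. This gives $(2k\log_2 n)^{O(k)}$ branches.

If $\log_2n\le k^2$, this number is $2^{O(k\log k)}$. Otherwise $k<\sqrt{\log_2n}$, and it is $n^{o(1)}$. This completes the proof of Theorem 2. ∎

## 5. Consequences

In the following problems, edges have positive integer weights, and we seek a minimum-weight solution among those with at most $k$ edges.

**Corollary 10.** Up to factors polynomial in the input size, there are deterministic algorithms with these running times:

1. $2^{O(k)}$ for Weighted $st$-Cut in undirected graphs;
2. $2^{O(k\log k)}$ for Weighted $st$-Cut in directed graphs;
3. $2^{O(k)}$ for Weighted Edge Bipartization.

The previous bounds for the first two problems were $2^{O(k\log k)}$, randomized [8], and $2^{O(k^4\log k)}$ [7].

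*Proof.* For 1 and 2 we argue as in [7, 8]. An optimal solution $Z$ is a minimal cut. Give each original edge $e$ the capacity $M+w(e)$, where $M$ exceeds the total weight. For each listed set $A$, compute a minimum-capacity cut of $G+A$, if one exists. Every such cut is a cut of $G$. When $A$ augments $Z$, the computed cut has $|Z|$ edges and weight at most $w(Z)$. Return the lightest computed cut with at most $k$ edges.

For 3, use the $2^k\cdot\mathrm{poly}$ algorithm of Guo et al. [5] to find a set $X$ of at most $k$ edges such that $G-X$ is bipartite. If there is none, there is no solution. Fix a proper 2-coloring of $G-X$. Any other 2-coloring differs from it on some vertex set $U$, and an edge outside $X$ is monochromatic in that coloring exactly when it lies in $\delta(U)$.

Try each of the at most $4^k$ choices of $U\cap V(X)$. The choice determines the monochromatic edges of $X$, which we charge to the budget. Merge $U\cap V(X)$ into a new vertex $s$, and the rest of $V(X)$ into a new vertex $t$. What remains is undirected Weighted $st$-Cut in $G-X$. ∎

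Theorem 2 has the same form as Theorems 3.1 and 3.2 of the arXiv version of [7], so it can replace them in their applications, including [2, 9, 10]. In [3], where the cuts have at most $r=(kd)^2$ edges, it reduces the flow-augmentation factor from $r^{O(r^4)}$ to $r^{O(r)}$.

It remains open whether probability $2^{-O(k)}$ can be achieved in directed graphs.
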